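\documentclass[11pt]{amsart}
\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{hyperref}

\newcommand\abs[1]{\lvert #1\rvert}
\newcommand\pack{\textsf{pack}}
\newcommand\cover{\textsf{cover}}
\newcommand\opt{\textsf{opt}}
\newcommand\Oh{\mathcal{O}}
\newcommand\Nz{\mathbb{N}_0}

\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{PROP}[THM]{Proposition}

\begin{document}
\title{A tight Erd\H{o}s-P\'osa bound for chordless cycles and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A hole, or chordless cycle, is an induced cycle with at least four vertices. Kim and Kwon proved that a graph without $k+1$ vertex-disjoint holes can be made chordal by deleting $\Oh(k^2\log k)$ vertices. We improve this bound to $\Oh(k\log k)$, which is best possible up to a constant factor. The packing or the deletion set can be found in polynomial time. With the same tools, we obtain a constant-factor approximation algorithm for \textsc{Chordal Vertex Deletion}, even with vertex weights.
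\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

Graphs are finite and simple unless they are called multigraphs, and logarithms are binary. A class $\mathcal C$ of graphs has the \emph{Erd\H{o}s-P\'osa property} with \emph{gap function} $f$ if, for every positive integer $k$, every graph has
\begin{itemize}
\item $k+1$ vertex-disjoint subgraphs that belong to $\mathcal C$, or
\item a set of at most $f(k)$ vertices meeting all such subgraphs.
\end{itemize}
Erd\H{o}s and P\'osa~\cite{EP} showed that the best gap function for cycles has order $k\log k$. The upper bound $\Oh(k\log k)$ has since been extended to long cycles~\cite{MNSW}, to cycles through a prescribed vertex set~\cite{PW}, and to models of any fixed planar minor~\cite{CHJR}.

Here we consider the corresponding question for \emph{holes}, that is, induced cycles of length at least $4$. Answering a question of Jansen and Pilipczuk~\cite{JP}, Kim and Kwon~\cite{KK} proved that holes have the Erd\H{o}s-P\'osa property with a gap function $\Oh(k^2\log k)$. They also observed a lower bound $\Omega(k\log k)$, obtained by subdividing every edge of the examples of Erd\H{o}s and P\'osa, and asked whether their upper bound can be improved. Huynh and Kwon~\cite{HK} gave a shorter proof of a more general theorem, again with the bound $\Oh(k^2\log k)$, and to our knowledge this has remained the best bound. Czy\.zewska \emph{et al.}~\cite{CMPRR} recently proved an $\Oh(k\log k)$ bound in a different setting, in which the packed holes are pairwise non-adjacent and the holes are hit by closed neighborhoods. That result does not bound the number of deleted vertices.

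We determine the order of the gap function for holes.

\begin{THM}\label{thm:main}
There are a constant $c$ and a polynomial-time algorithm that takes a graph $G$ and a positive integer $k$, and returns $k+1$ vertex-disjoint holes of $G$ or a set of at most $ck\log(k+1)$ vertices meeting all holes of $G$.
\end{THM}

For large $k$, the proof gives the bound $(48+o(1))k\log k$. It does not use the results of~\cite{KK,HK} on packing and covering.

A graph without holes is \emph{chordal}. In the weighted \textsc{Chordal Vertex Deletion} problem, we are given an $n$-vertex graph with non-negative vertex weights and look for a vertex set of minimum weight whose deletion leaves a chordal graph. Without weights, approximation factors $\Oh(\opt^2\log\opt\log n)$, $\Oh(\opt\log^2 n)$, and $\Oh(\opt\log\opt)$ were obtained in \cite{JP}, \cite{ALMSZa}, and \cite{KK}, respectively. Agrawal \emph{et al.}~\cite{ALMSZb} achieved the factor $\Oh(\log^2 n)$, also with weights. Ahn, Kim, and Lee~\cite{AKL} obtained a constant factor for deletion to ptolemaic graphs, a subclass of chordal graphs, and left the chordal case open. Theorem~\ref{thm:main} yields the factor $\Oh(\log\opt)$ without weights, and this is the limit of any argument that compares a solution with a packing of holes. The structure behind the proof, however, gives more.

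\begin{THM}\label{thm:approx}
Weighted \textsc{Chordal Vertex Deletion} has a polynomial-time approximation algorithm of factor $800$.
\end{THM}

Theorem~\ref{thm:main} also has a weighted form. Write $\Nz$ for the set of non-negative integers. For $w:V(G)\to\Nz$, a \emph{$w$-packing} is a multiset of holes that uses each vertex $v$ at most $w(v)$ times. Let $\pack(G,w)$ be the largest size of a $w$-packing, and let $\cover(G,w)$ be the least weight of a set meeting all holes.

\begin{COR}\label{cor:weighted}
If $k=\pack(G,w)$, then $\cover(G,w)=\Oh(k\log(k+1))$. The same holds when holes are replaced by cycles in both definitions.
\end{COR}

For cycles, the bound $\Oh(k^2\log k)$ was given in~\cite{KK}.

Our proofs represent a graph by cliques placed on the nodes of an auxiliary graph. Representations of this kind are the graph-decompositions of Diestel, Jacobs, Knappe, and Kurkofka~\cite{DJKK}. Abrishami, Knappe, and Kobler~\cite{AKK} and Abrishami and Knappe~\cite{AK} developed the theory of locally chordal graphs, and in~\cite{AK} such graphs are described by graph-decompositions into cliques. We need a version that applies to every $C_4$-free graph, and we prove what we use about it. The idea of choosing a cycle with few branching points, because it meets every minimal solution in few vertices, comes from the work of Bar-Yehuda, Geiger, Naor, and Roth~\cite{BGNR} on \textsc{Feedback Vertex Set}. Theorem~\ref{thm:approx} uses the local ratio technique~\cite{BE}, with weights that imitate the degree-proportional weights in~\cite{BBF}.

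Section~\ref{sec:prelim} collects notation and known results. In Section~\ref{sec:overview} we state two core theorems, derive Theorem~\ref{thm:main} from the first, and outline their proofs. Section~\ref{sec:structure} develops the common tools, and Sections~\ref{sec:hole} and~\ref{sec:weights} prove the core theorems. Corollary~\ref{cor:weighted} and Theorem~\ref{thm:approx} are deduced in Section~\ref{sec:applications}.

\section{Preliminaries}\label{sec:prelim}

We write $N(v)$ for the set of neighbors of $v$. A \emph{clique} is a set of pairwise adjacent vertices, and it may be empty. A hole has at most two vertices in any clique. A graph is \emph{$C_4$-free} if it has no hole of length $4$. For a function $w$ on vertices, $w(Y)$ is the sum of $w$ over $Y$, and $\mathbf 1_R$ is the indicator function of a set $R$. A shortest hole, if there is one, can be found in polynomial time~\cite[Section 2]{KK}.

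A \emph{deletion set} of $G$ is a set $Y\subseteq V(G)$ such that $G-Y$ is chordal. It is \emph{minimal} if no proper subset is a deletion set. In that case, each $y\in Y$ lies on a hole that has no other vertex in $Y$.

\begin{LEM}\label{lem:extend}
If $Y$ is a minimal deletion set of $G-v$, then $Y$ or $Y\cup\{v\}$ is a minimal deletion set of $G$.
\end{LEM}
\begin{proof}
The set $Y\cup\{v\}$ is a deletion set of $G$, and every deletion set of $G$ contained in it contains $Y$.
\end{proof}

A \emph{clique tree} of a graph is a tree whose nodes are the maximal cliques, such that for each vertex the nodes containing it induce a subtree. For the graph with no vertices, this is the single node $\emptyset$.

\begin{THM}[Gavril~\cite{Gavril}; see also~\cite{BP}]\label{thm:cliquetree}
Every chordal graph has a clique tree, and one can be found in polynomial time.
\end{THM}

\begin{THM}[Diestel and Rempel~\cite{DR}]\label{thm:girth}
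Let $t$ be a positive integer. Every graph of minimum degree at least $3$ and girth greater than $6\log t+3$ has a minor of minimum degree greater than $t$.
\end{THM}

Recall that every minor of a graph of treewidth at most $t$ has minimum degree at most $t$. We also need a small extension of Farber's bound~\cite{Farber} on the number of maximal cliques in a $C_4$-free graph, which is the case $K=\emptyset$ below.

\begin{LEM}\label{lem:cliques}
Let $H$ be a $C_4$-free graph with a clique $K$, and let $x=\abs{V(H)\setminus K}$. Then $H$ has at most $1+\binom{x+1}{2}$ maximal cliques, and they can be listed in polynomial time.
\end{LEM}
\begin{proof}
List $V(H)\setminus K$ as $v_1,\ldots,v_x$ so that $\abs{N(v_i)\cap K}$ is non-decreasing, and let $H_i=H[K\cup\{v_1,\ldots,v_i\}]$. The graph $H_0$ has one maximal clique. We show that $H_i$ has at most $i$ more maximal cliques than $H_{i-1}$.

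The map $M\mapsto M\setminus\{v_i\}$ is injective on the maximal cliques of $H_i$. Consider a maximal clique $M$ whose image is not maximal in $H_{i-1}$. Then $v_i\in M$, and some $u\in V(H_{i-1})\setminus M$ is adjacent to all of $M\setminus\{v_i\}$ but not to $v_i$. The common neighbors of $u$ and $v_i$ in $H_{i-1}$ form a clique, since $H$ is $C_4$-free. This clique must be $M\setminus\{v_i\}$, so $u$ determines $M$.

There are at most $i-1$ choices of $u$ outside $K$. Suppose that $u\in K$ and that some $v_j$ with $j<i$ is adjacent to both $u$ and $v_i$. By the choice of the order, some $u'\in K$ is adjacent to $v_i$ and not to $v_j$, and $uv_jv_iu'u$ is a hole of length $4$. Hence every choice of $u\in K$ gives $M=(N(v_i)\cap K)\cup\{v_i\}$. This proves the bound, and it also shows how to compute the maximal cliques of $H_i$ from those of $H_{i-1}$.
\end{proof}

\section{Terminology and a proof overview}\label{sec:overview}

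A set $R\subseteq V(G)$ is \emph{$\ell$-light} in $G$ if every minimal deletion set of $G$ has at most $\ell$ vertices in $R$. A hole is $\ell$-light if its vertex set is. A light hole can be arbitrarily long. We set
\[h(x)=48\log(x+1)+12.\]
The two core results are the following.

\begin{THM}\label{thm:core}
Given a non-chordal graph $G$ and a deletion set $X$ of $G$, one can find in polynomial time a hole that is $h(\abs X)$-light in $G$.
\end{THM}

\begin{THM}\label{thm:core2}
Given a non-chordal graph $G$, one can find in polynomial time a function $u:V(G)\to\Nz$ and a number $\lambda>0$ such that $u(Y)\ge\lambda$ for every deletion set $Y$, and $u(Y)\le 800\lambda$ for every minimal deletion set $Y$.
\end{THM}

To obtain Theorem~\ref{thm:main}, we pack light holes greedily.

\begin{PROP}\label{prop:greedy}
Given a graph $G$, a function $w:V(G)\to\Nz$, and a deletion set $X$, one can find in polynomial time a minimal deletion set $Y$ and a $w$-packing of some size $p$ such that $w(Y)\le p\cdot h(\abs X)$.
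\end{PROP}
\begin{proof}
We argue by recursion, recording holes together with their multiplicities. If $G$ is chordal, take $Y=\emptyset$ and $p=0$. If $w(v)=0$ for some $v$, recurse on $G-v$ and $X\setminus\{v\}$, and apply Lemma~\ref{lem:extend}. This is enough because $h$ is increasing.

Otherwise, let $C$ be the hole given by Theorem~\ref{thm:core}, let $\varepsilon$ be the least weight on $C$, and let $w'=w-\varepsilon\mathbf 1_{V(C)}$. Recursion on $(G,w',X)$ gives a minimal deletion set $Y$ and a $w'$-packing of size $p'$. Adding $\varepsilon$ copies of $C$ gives a $w$-packing, and
\[w(Y)=w'(Y)+\varepsilon\abs{Y\cap V(C)}\le (p'+\varepsilon)\,h(\abs X).\]
Each call deletes a vertex or creates a vertex of weight $0$, so there are at most $2\abs{V(G)}+1$ calls.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:greedy} with all weights equal to $1$, starting from $X=V(G)$. As long as $\abs Y<\abs X$, replace $X$ by $Y$ and repeat. We end with a deletion set $X$ and $p$ vertex-disjoint holes such that $\abs X\le p\cdot h(\abs X)$. If $p\ge k+1$, return $k+1$ of the holes. Otherwise return $X$. Its size $x$ satisfies
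\begin{equation}\label{eq:fix}
x\le k\cdot h(x).
\end{equation}
As $h(x)=\Oh(\sqrt{x+1})$, this gives $x=\Oh(k^2)$. Substituting in~\eqref{eq:fix} gives $x=\Oh(k\log(k+1))$, and substituting once more gives $x\le(48+o(1))k\log k$.
\end{proof}

\subsection{Clique models}
A \emph{clique model} of a graph $H$ is a graph $\Gamma$, whose vertices we call \emph{nodes}, together with a clique $B_s$ of $H$ for each node $s$, called its \emph{bag}, such that
\begin{itemize}
\item[$(\ast)$] for every clique $K$ of $H$, the subgraph $\Gamma_K$ of $\Gamma$ induced by $\{s:K\subseteq B_s\}$ is non-empty and connected.
\end{itemize}
In particular, $\Gamma=\Gamma_\emptyset$ is connected, and two vertices of $H$ are adjacent exactly when they share a bag. For an edge $e=st$ of $\Gamma$, let $S_e=B_s\cap B_t$. The vertices of $S_e$ are said to \emph{cover} $e$. The edge $e$ is \emph{redundant} if it lies on a cycle of $\Gamma_{S_e}$, and the model is \emph{tight} if no edge is redundant.

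A \emph{thread} is a path or cycle $P=s_0s_1\cdots s_\ell$ of $\Gamma$, with $\ell\ge1$, whose \emph{inner} nodes $s_1,\ldots,s_{\ell-1}$ have degree $2$ in $\Gamma$. Its \emph{ends} are $s_0$ and $s_\ell$, and it is \emph{closed} if $s_0=s_\ell$. A cycle of $\Gamma$ that contains an edge of $P$ contains all of $P$. We use three further notions.
\begin{itemize}
\item $D(P)$ is the intersection of the bags of $P$. Equivalently, it is the intersection of the sets $S_e$ over $e\in E(P)$.
\item The \emph{interior} $I(P)$ is the set of vertices that lie in some bag of $P$ but not in $B_{s_0}\cup B_{s_\ell}$.
\item A \emph{strand} of $P$ is a vertex set that meets $S_e\setminus D(P)$ for every $e\in E(P)$ with $S_e\neq D(P)$.
\end{itemize}
Threads and the sets $D(P)$ are analogues of the tunnels and the dominating vertices in~\cite{KK}.

\subsection{Outline}
We may assume that $G$ is $C_4$-free, so that it has a tight clique model of polynomial size. In a tight model, the bags along any cycle contain a hole. Moreover, every thread has a light strand, however long the thread is. Together these facts turn a cycle made of $q$ threads into a $4q$-light hole. A deletion set $X$ yields a tight model of treewidth $\Oh(\abs X^2)$, and then Theorem~\ref{thm:girth} supplies a cycle with $q=\Oh(\log(\abs X+1))$. This proves Theorem~\ref{thm:core}.

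For Theorem~\ref{thm:core2}, we rearrange the model and pass to an induced subgraph until the branching nodes have bounded average degree and none of them can be removed by a local move. Every deletion set selects a spanning tree of the model, in which many branching nodes no longer branch. At each such node, the deletion set has to meet a light set that we can specify in advance.

\section{Structural properties of clique models}\label{sec:structure}

In this section, $\Gamma$ is a clique model of a graph $H$.

\subsection{Operations}

\begin{LEM}\label{lem:operations}
\begin{enumerate}[(a)]
\item If $e$ is redundant, then $\Gamma-e$ is a clique model of $H$ with no new redundant edge.
\item Removing a set $Z$ from all bags gives a clique model of $H-Z$. An edge can become redundant only if it was covered by a vertex of $Z$.
\item \textup{(Pruning)} If a node $s$ has a unique neighbor $t$, then $\Gamma-s$, with the same bags, is a clique model of $H-(B_s\setminus B_t)$ with no new redundant edge. No hole of $H$ meets $B_s\setminus B_t$.
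\item \textup{(Sliding)} Suppose that $\Gamma$ is tight, $e=st$ is an edge, and $s'\neq s$ is joined to $s$ by a path in $\Gamma_{S_e}-e$. Then replacing $e$ by $e'=s't$ gives a tight clique model of $H$, and $S_{e'}=S_e$.
\end{enumerate}
\end{LEM}
\begin{proof}
(a) If $e$ is an edge of $\Gamma_K$, then $K\subseteq S_e$. So $\Gamma_K$ contains $\Gamma_{S_e}$, and $e$ lies on a cycle of $\Gamma_K$.

(b) For every clique $K$ disjoint from $Z$, the graph $\Gamma_K$ is unchanged.

(c) By $(\ast)$, a vertex of $B_s\setminus B_t$ lies in no other bag. Its neighbors therefore form a clique, and it lies on no hole. If a clique $K$ avoids $B_s\setminus B_t$ and $\Gamma_K$ contains $s$, then $\Gamma_K$ also contains $t$, so $\Gamma_K-s$ is non-empty and connected.

(d) The edge $e$ is a bridge of $\Gamma_{S_e}$ that separates $s'$ from $t$. Hence $s'$ and $t$ are distinct and non-adjacent in $\Gamma$. The clique $L=B_{s'}\cap B_t$ contains $S_e$, so $\Gamma_L$ is a connected subgraph of $\Gamma_{S_e}$ containing $s'$ and $t$. It must contain $e$, and thus $L=S_e$. For a clique $K\not\subseteq S_e$, the replacement does not change $\Gamma_K$. For $K\subseteq S_e$, the graph $\Gamma_K$ stays connected because $\Gamma_K-e$ contains a path from $s$ to $s'$. So we obtain a clique model $\Gamma'$.

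Suppose that an edge $f$ lies on a cycle of $\Gamma'_{S_f}$. Since $\Gamma$ is tight, this cycle contains $e'$, and so $S_f\subseteq S_e$. The inclusion is proper, because $e'$ is a bridge of $\Gamma'_{S_e}$. Thus $f\neq e'$, and $f$ is not an edge of $\Gamma_{S_e}$. Replacing $e'$ on the cycle by a path from $s'$ to $t$ in $\Gamma_{S_e}$ shows that the ends of $f$ are connected in $\Gamma_{S_f}-f$. This contradicts the tightness of $\Gamma$.
\end{proof}

\subsection{Spanning trees}
The next lemma uses the usual exchange argument for clique trees; see~\cite{BP}.

\begin{LEM}\label{lem:tree}
If $H-Y$ is chordal, then $\Gamma$ has a spanning tree $T$ such that, for every $f\in E(\Gamma)\setminus E(T)$, the set $S_f\setminus Y$ is contained in every bag of the cycle in $T+f$.
\end{LEM}
\begin{proof}
Call a tree on $V(\Gamma)$ \emph{good} if, for each $v\in V(H)\setminus Y$, the nodes whose bags contain $v$ induce a subtree. It suffices to find a good tree that is a subgraph of $\Gamma$.

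By $(\ast)$, each maximal clique of $H-Y$ equals $B_s\setminus Y$ for some node $s$. Choose one such node for each maximal clique, and join these nodes as in a clique tree of $H-Y$. Attach every other node $s$ as a leaf to a chosen node whose bag contains $B_s\setminus Y$. This is a good tree.

Now let $T$ be a good tree with as many edges of $\Gamma$ as possible, and suppose that $st\in E(T)\setminus E(\Gamma)$. Let $K=(B_s\cap B_t)\setminus Y$. As $\Gamma_K$ is connected, one of its edges $e$ joins the two components of $T-st$. Both ends of $e$ have $K$ in their bags, so $T-st+e$ is good. This contradicts the choice of $T$.
\end{proof}

\begin{COR}\label{cor:tree}
A tight clique model of $H$ is a tree if and only if $H$ is chordal.
\end{COR}
\begin{proof}
If $H$ is chordal, apply Lemma~\ref{lem:tree} with $Y=\emptyset$. Any edge outside $T$ would be redundant. Conversely, a tree can be pruned to a single node without losing a hole, and the graph that remains is complete.
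\end{proof}

\begin{LEM}\label{lem:broken}
Let $Y$ and $T$ be as in Lemma~\ref{lem:tree}, let $P$ be a thread, and let $f\in E(P)\setminus E(T)$. Then $S_f=D(P)$, or $Y$ meets every strand of $P$.
\end{LEM}
\begin{proof}
The cycle in $T+f$ contains $P$, so $S_f\setminus Y\subseteq D(P)$. In other words, $S_f\setminus D(P)\subseteq Y$.
\end{proof}

\subsection{Threads}
Fix a thread $P=s_0s_1\cdots s_\ell$, which we picture from left to right. Write $B_i=B_{s_i}$, $e_i=s_{i-1}s_i$, $I=I(P)$, and $D=D(P)$. Condition $(\ast)$ for single vertices has two consequences.
\begin{itemize}
\item A vertex of $I$ lies in the bags of some consecutive inner nodes of $P$, its \emph{interval}, and in no other bag of $\Gamma$.
\item For a vertex $v\notin I$, the set $\{i:v\in B_i\}$ is the union of an initial segment and a final segment of $\{0,\ldots,\ell\}$. We take these segments to be maximal and call them the \emph{prefix} and the \emph{suffix} of $v$. Either may be empty.
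\end{itemize}

\begin{LEM}\label{lem:crossing}
Let $C$ be a hole of $H$ that meets $I$. Then $C$ avoids $D$, every edge of $P$ is covered by a vertex of $C$, and $C-I$ is a non-empty path.
\end{LEM}
\begin{proof}
Observe first that if $z\in V(C)\cap I$, then no other vertex of $C$ lies in all bags containing $z$. Such a vertex would be a neighbor of $z$ on $C$ and would be adjacent to the other neighbor of $z$ on $C$. In particular, $C$ avoids $D$.

Suppose that no vertex of $C$ covers $e_i$. By symmetry, assume that some vertex of $V(C)\cap I$ has its interval to the left of $e_i$. Among such vertices, choose $z$ whose interval starts last, say at $s_j$. A neighbor $v$ of $z$ on $C$ lies in some $B_{j'}$ with $j\le j'<i$. If $v\in I$, then the interval of $v$ lies to the left of $e_i$ and starts no later than $s_j$. If $v\notin I$, then $j'$ is in the prefix of $v$, since $v$ does not cover $e_i$. In both cases $v\in B_j$. So the two neighbors of $z$ on $C$ are adjacent, a contradiction.

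Suppose that $C[V(C)\cap I]$ is disconnected. Then some edge $e_i$ is covered by no vertex of $V(C)\cap I$ and has intervals of such vertices on both sides. The vertex of $C$ that covers $e_i$ is not in $I$, so it lies in all bags on one side of $e_i$. This contradicts the first observation. Thus $C[V(C)\cap I]$ is connected. A vertex of $C$ covering $e_1$ is not in $I$, and it follows that $C-I$ is a non-empty path.
\end{proof}

\begin{LEM}\label{lem:strand}
\begin{enumerate}[(a)]
\item If $I=\emptyset$, then $P$ has a strand with at most two vertices.
\item Suppose that $H$ is an induced subgraph of $G$ containing all holes of $G$. Then $P$ has a strand $J_0\cup J_1$ such that $J_0\subseteq B_0\cup B_\ell$, $\abs{J_0}\le2$, and $J_1$ is $2$-light in $G$.
\end{enumerate}
These strands can be found in polynomial time.
\end{LEM}
\begin{proof}
Among the vertices of $(B_0\cup B_\ell)\setminus D$, if there are any, choose one with a longest prefix and one with a longest suffix, and let $J_0$ consist of these. Every edge of $P$ covered by a vertex outside $I\cup D$ is covered by a vertex of $J_0$. Hence $J_0\cup I$ is a strand, which proves (a).

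For (b), let $J_1\subseteq I$ be a smallest set such that $J_0\cup J_1$ is a strand. It can be found by the greedy algorithm for covering points by intervals. We may assume that $\abs{J_1}\ge3$. No three vertices of $J_1$ are pairwise adjacent, since their intervals would share a node, and then two of them would cover all edges covered by the third. It therefore suffices to show that $Y\cap I$ is a clique for every minimal deletion set $Y$ of $G$.

Suppose that $y,y'\in Y\cap I$ are distinct and non-adjacent. Choose holes $C$ and $C'$ with $V(C)\cap Y=\{y\}$ and $V(C')\cap Y=\{y'\}$. Both are holes of $H$, so Lemma~\ref{lem:crossing} applies to them. Let
\[R=(V(C)\cup V(C'))\setminus\{y,y'\}\qquad\text{and}\qquad O=R\setminus I.\]
Then $R$ avoids $Y\cup D$. No edge of $P$ is covered by both $y$ and $y'$, so every edge of $P$ is covered by a vertex of $R$. The graph $H[O]$ is connected, because the paths $C-I$ and $C'-I$ both meet the clique $S_{e_1}$.

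Let $Q\subseteq R\cap I$ be minimal such that $Q\cup O$ covers all edges of $P$. Then $J_0\cup Q$ is a strand, so $r:=\abs Q\ge3$. Each vertex of $Q$ covers an edge that no other vertex of $Q\cup O$ covers. Write $Q=\{z_1,\ldots,z_r\}$ so that these edges $f_1,\ldots,f_r$ appear from left to right. The interval of $z_j$ lies to the right of $f_{j-1}$ and to the left of $f_{j+1}$, whenever these edges exist. The prefixes of the vertices of $O$ lie to the left of $f_1$, and their suffixes lie to the right of $f_r$. Consequently, $z_1$ and $z_3$ are non-adjacent, and $z_2$ has no neighbor in $Q\cup O$ other than $z_1$ and $z_3$.

On the other hand, each edge between $f_j$ and $f_{j+1}$ is covered by $z_j$ or $z_{j+1}$. So these two vertices share a bag, and $z_1z_2\cdots z_r$ is a path. The edge immediately to the left of the interval of $z_1$ is covered by a vertex of $O$, so $z_1$ has a neighbor in $O$. Likewise, $z_r$ has a neighbor in $O$. Hence there is a path from $z_1$ to $z_3$ in $H[Q\cup O]-z_2$. A shortest such path forms a hole with $z_2$. This hole avoids $Y$, a contradiction.
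\end{proof}

\section{Finding a light hole}\label{sec:hole}

We first construct a tight model of small treewidth.

\begin{LEM}\label{lem:model}
Given a $C_4$-free graph $G$ and a deletion set $X$ of size $x$, one can construct in polynomial time a tight clique model of $G$ of treewidth at most $x^2+x+1$.
\end{LEM}
\begin{proof}
Let $T$ be a clique tree of $G-X$. The nodes of $\Gamma$ are the pairs $(L,M)$, where $L$ is a node of $T$ and $M$ is a maximal clique of $G[L\cup X]$. The bag of $(L,M)$ is $M$. Join two distinct nodes $(L,M)$ and $(L',M')$ whenever $L=L'$ or $LL'\in E(T)$.

Let $K$ be a clique of $G$. The nodes $L$ of $T$ that contain $K\setminus X$ form a non-empty subtree. They are exactly the first coordinates of the nodes of $\Gamma_K$. So $\Gamma_K$ is non-empty and connected, and $\Gamma$ is a clique model.

By Lemma~\ref{lem:cliques}, at most $\mu=1+\binom{x+1}2$ nodes have a given first coordinate, and $\Gamma$ can be constructed in polynomial time. Root $T$, and assign to each $L$ the nodes of $\Gamma$ whose first coordinate is $L$ or its parent. This is a tree-decomposition of $\Gamma$ of width at most $2\mu-1=x^2+x+1$. Finally, delete redundant edges one at a time until the model is tight, using Lemma~\ref{lem:operations}(a).
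\end{proof}

\begin{LEM}\label{lem:cycle}
Let $H$ be an induced subgraph of $G$ containing all holes of $G$, and let $\Gamma$ be a tight clique model of $H$. Given a cycle of $\Gamma$ that is the concatenation of $q$ threads, one can find in polynomial time a hole that is $4q$-light in $G$.
\end{LEM}
\begin{proof}
Let $W$ be the union of the bags at the $q$ ends of the threads and the $q$ strands given by Lemma~\ref{lem:strand}(b). Then $W$ is a union of $q$ cliques and $q$ sets that are $2$-light. Hence every hole in $H[W]$ is $4q$-light, and it remains to show that there is one.

Suppose not, and apply Lemma~\ref{lem:tree} to $Y=V(H)\setminus W$. Some edge $f$ of the given cycle is not in $T$. Let $P$ be the one of the $q$ threads that contains $f$. As $Y$ avoids a strand of $P$, Lemma~\ref{lem:broken} gives $S_f=D(P)\subseteq W$. So $S_f=S_f\setminus Y$ is contained in every bag of the cycle in $T+f$. This means that $f$ is redundant, a contradiction.
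\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
A hole of length $4$ is $4$-light, so assume that $G$ is $C_4$-free. Let $x=\abs X$. Take the model from Lemma~\ref{lem:model} and prune it as long as possible. We obtain a tight clique model $\Gamma$ of an induced subgraph containing all holes of $G$. Its treewidth is at most $(x+1)^2$. By Corollary~\ref{cor:tree} it is not a tree, so it has minimum degree at least $2$.

If $\Gamma$ is a cycle, then it is a closed thread, and we apply Lemma~\ref{lem:cycle} with $q=1$. Otherwise, suppress all nodes of degree $2$ to obtain a multigraph $\Gamma^*$ of minimum degree at least $3$, whose edges correspond to threads. Find a shortest cycle of $\Gamma^*$, counting loops and pairs of parallel edges as cycles, and let $q$ be its length. If $q\ge3$, then $\Gamma^*$ is a simple graph and a minor of $\Gamma$, so it has no minor of minimum degree greater than $(x+1)^2$. By Theorem~\ref{thm:girth}, in every case
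\[q\le 12\log(x+1)+3.\]
Thus $4q\le h(x)$, and Lemma~\ref{lem:cycle} gives the required hole.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Finding a light weight function}\label{sec:weights}

We now prove Theorem~\ref{thm:core2}. If $G$ has a hole $C$ of length at most $7$, we take $u=\mathbf 1_{V(C)}$ and $\lambda=1$. For the rest of the section, $G$ is a fixed non-chordal graph all of whose holes have length at least $8$, and lightness always refers to $G$.

\subsection{Frames}
A \emph{frame} consists of an induced subgraph $H$ of $G$, a tight clique model $\Gamma$ of $H$, and a non-empty set $A$ of nodes, called \emph{anchors}, that contains every node of degree other than $2$. The edges of $\Gamma$ are partitioned into threads whose ends are anchors and whose inner nodes are not. We call these threads \emph{links}. We write $a$ for the number of anchors and $m$ for the number of links. Note that $\Gamma$ is a tree if and only if $m<a$. A frame is \emph{light} if each link is given together with a $4$-light strand.

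For distinct links $P$ and $P'$ with a common end, we say that $P'$ \emph{absorbs} $P$ if some edge $f$ of $P$ satisfies $S_f=D(P)\subseteq D(P')$. A frame with no closed link may admit the following \emph{reductions}.

\begin{enumerate}[(R1)]
\item Suppose that an anchor $s$ has degree $1$. Prune $s$ and the inner nodes of its link, and remove $s$ from $A$.
\item Suppose that $P_1$ and $P_2$ are distinct links at an anchor $s$, and that every other link at $s$ is absorbed by $P_1$ or $P_2$. For each such link $P$ in turn, choose $P_i$ and an edge $f$ of $P$ with $S_f=D(P)\subseteq D(P_i)$. Slide the end of $f$ nearer to $s$ along $P$ to $s$, and on along $P_i$ to the other end of $P_i$. Then prune the inner nodes of $P$ left hanging from $s$. At the end $s$ has degree $2$, and we remove it from $A$, so that $P_1$ and $P_2$ form one \emph{merged link}.
\end{enumerate}

\begin{LEM}\label{lem:reduction}
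A reduction produces a frame, loses no hole of $H$, and decreases both $a$ and $m$ by one. Every link of the new frame other than the merged link arises from a single old link, and every strand of that old link is a strand of the new one.
\end{LEM}
\begin{proof}
All bags along each sliding path contain $S_f$. So Lemma~\ref{lem:operations}(c) and (d) show that we keep a tight model with the same holes, and that no set $S_e$ changes. As no link at $s$ is closed, some anchor other than $s$ remains. The counts of anchors and links are immediate.

An absorbed link $P$ is replaced by a link $P'$ consisting of the slid edge $f$ and the part of $P$ beyond $f$. Since $S_f=D(P)$, we have $D(P')=D(P)$, and so every strand of $P$ is a strand of $P'$. Apart from the merged link, all other remaining links are unchanged.
\end{proof}

We use one more operation on frames. To \emph{erase} a set $Z\subseteq V(H)$, remove $Z$ from $H$ and from all bags. Then, while there is a redundant edge, delete it and prune the inner nodes of its link. By Lemma~\ref{lem:operations}(a)--(c), the result is a frame with the same anchors. A link in which no edge is covered by a vertex of $Z$ survives with the same sets $S_e$, and hence with the same strands.

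In particular, erasing the interior of a link $P$ does not affect any other link in this sense. The link $P$ either disappears or is left with an empty interior. In the latter case it has a strand with at most two vertices, by Lemma~\ref{lem:strand}(a).

\subsection{Making the frame sparse}

\begin{LEM}\label{lem:thin}
Given a light frame with $m\ge4a$, one can find in polynomial time a light frame with the same anchors, at least $m/2$ links, and a smaller graph $H$.
\end{LEM}
\begin{proof}
If some link has a non-empty interior, erase this interior. The new frame is light and has at least $m-1\ge m/2$ links.

Suppose that all interiors are empty. As $m\ge a$, Corollary~\ref{cor:tree} shows that $H$ has a hole $C$. The bags of a link are contained in the union of its two end bags, so together they contain at most four vertices of $C$. Since $C$ has at least eight vertices, some $v\in V(C)$ appears in the bags of at most $m/2$ links. Erase $\{v\}$. At least $m/2$ links survive. Their interiors are still empty, so the new frame is light by Lemma~\ref{lem:strand}(a).
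\end{proof}

\begin{PROP}\label{prop:frame}
One can find in polynomial time a light frame such that
\begin{enumerate}[(i)]
\item some link is closed, or
\item no link is closed, no reduction applies, and $a\le m<4a$.
\end{enumerate}
\end{PROP}
\begin{proof}
Start with the tight model of $G$ given by Lemma~\ref{lem:model} for $X=V(G)$, and make every node an anchor. Apply reductions until a closed link appears or no reduction applies. The resulting graph $H$ contains all holes of $G$. So $m\ge a$ by Corollary~\ref{cor:tree}, and Lemma~\ref{lem:strand}(b) provides a $4$-light strand for every link. If neither (i) nor (ii) holds, then $m\ge4a$.

From here on we maintain a light frame with $m\ge2a$. While neither (i) nor (ii) holds, we perform one of the following steps.
\begin{itemize}
\item If a reduction applies, perform it, and in the case of (R2) erase the interior of the merged link. By Lemma~\ref{lem:reduction} and the remarks after it, the frame stays light, $a$ decreases by one, and $m$ decreases by at most two.
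\item Otherwise $m\ge4a$. Apply Lemma~\ref{lem:thin}, which leaves at least $2a$ links.
\end{itemize}
Both steps preserve the inequality $m\ge2a$. Each step decreases $a+\abs{V(H)}$, so the process ends in polynomial time.
\end{proof}

\subsection{Proof of the second core theorem}

\begin{proof}[Proof of Theorem~\ref{thm:core2}]
Take the frame from Proposition~\ref{prop:frame}. For a link $P$, let $J(P)$ be its given $4$-light strand. If $Y$ is a deletion set of $G$, then $H-Y$ is chordal, and we write $T_Y$ for a spanning tree of $\Gamma$ as in Lemma~\ref{lem:tree}.

Suppose first that some link $P$ is closed. For every deletion set $Y$, some edge $f$ of $P$ is not in $T_Y$. We have $S_f\neq D(P)$, as otherwise $f$ would be redundant. So $Y$ meets $J(P)$ by Lemma~\ref{lem:broken}, and we can take $u=\mathbf 1_{J(P)}$ and $\lambda=1$.

Now suppose that (ii) holds. Let $d(s)$ denote the degree of an anchor $s$, which is the number of links at $s$. Since $\Gamma$ is connected and has an edge, $d(s)\ge1$. Since no reduction applies, $d(s)\ge3$. Let $A_0$ be the set of anchors of degree at most $22$. From
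\[\sum_{s\in A}(d(s)-3)=2m-3a<5a\]
we get $\abs{A\setminus A_0}<a/4$. For $s\in A_0$, let $R_s$ consist of
\begin{itemize}
\item the vertices of $J(P)$, for each link $P$ at $s$, and
\item one vertex of $D(P)\setminus D(P')$, for each ordered pair $(P,P')$ of links at $s$ for which this set is non-empty.
\end{itemize}
Define $u=\sum_{s\in A_0}\mathbf 1_{R_s}$ and $\lambda=a/4$. A minimal deletion set $Y$ has at most $4d(s)+d(s)(d(s)-1)\le25d(s)$ vertices in $R_s$. Therefore
\[u(Y)\le25\cdot2m<200a=800\lambda.\]

It remains to bound $u(Y)$ from below for an arbitrary deletion set $Y$. Call a link \emph{intact} if all its edges are in $T_Y$. The intact links, viewed as edges, form a spanning tree on $A$. So fewer than $a/2$ anchors are incident with three or more intact links. Hence more than $a/4$ anchors $s\in A_0$ are incident with at most two intact links. It suffices to show that $Y$ meets $R_s$ for each such $s$.

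Choose distinct links $P_1$ and $P_2$ at $s$ so that every intact link at $s$ is one of them. As (R2) does not apply, there is a third link $P$ at $s$ that is absorbed by neither. The link $P$ is not intact, so it has an edge $f$ outside $T_Y$. If $S_f\neq D(P)$, then $Y$ meets $J(P)$ by Lemma~\ref{lem:broken}.

Assume that $S_f=D(P)$. The cycle in $T_Y+f$ contains $P$ and continues from $s$ along another link. That link is intact, so it is $P_i$ for some $i\in\{1,2\}$. By Lemma~\ref{lem:tree}, we have $D(P)\setminus Y\subseteq D(P_i)$. On the other hand, $D(P)\not\subseteq D(P_i)$, because $P_i$ does not absorb $P$. Thus a vertex was placed in $R_s$ for the pair $(P,P_i)$, and this vertex belongs to $Y$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Weighted packing and covering}

\begin{proof}[Proof of Corollary~\ref{cor:weighted}]
Deleting a vertex of weight $0$ changes neither parameter, so assume that all weights are positive. Let $X$ be a deletion set of minimum weight $x=\cover(G,w)$. Then $\abs X\le x$, and Proposition~\ref{prop:greedy} gives $x\le k\cdot h(x)$. If $k=0$, then $x=0$. Otherwise this is inequality~\eqref{eq:fix}, and $x=\Oh(k\log(k+1))$.

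For cycles, we follow~\cite{KK} and subdivide each edge $vv'$ by a new vertex of weight $\min\{w(v),w(v')\}$. The cycles of the old graph correspond to the holes of the new one. The new weights impose no further constraint on packings, and in a covering a new vertex can be replaced by a neighbor of the same weight. So the statement for cycles follows from the statement for holes.
\end{proof}

\subsection{Approximating \textsc{Chordal Vertex Deletion}}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Given $G$ and non-negative rational weights $w$, we compute recursively a minimal deletion set whose weight is at most $800$ times the optimum. If $G$ is chordal, return $\emptyset$. If $w(v)=0$ for some $v$, recurse on $G-v$, whose optimum is no larger, and apply Lemma~\ref{lem:extend}.

Otherwise, take $u$ and $\lambda$ from Theorem~\ref{thm:core2}. The function $u$ is not identically zero, since $V(G)$ is a deletion set. Let
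\[\varepsilon=\min\{w(v)/u(v):u(v)>0\}\qquad\text{and}\qquad w'=w-\varepsilon u,\]
and return the minimal deletion set $Y$ obtained by recursion on $(G,w')$. For every deletion set $Y^*$,
\[w(Y)=w'(Y)+\varepsilon u(Y)\le800w'(Y^*)+800\varepsilon\lambda\le800\bigl(w'(Y^*)+\varepsilon u(Y^*)\bigr)=800w(Y^*).\]
Each call deletes a vertex or creates a vertex of weight $0$, so there are at most $2\abs{V(G)}+1$ calls. Each call multiplies a common denominator of the weights by at most one value of $u$, so all numbers have polynomial size.
\end{proof}

\section{Concluding remarks}

The best gap function for holes has order $k\log k$, as it does for cycles. We have not optimized the constants in Theorems~\ref{thm:main} and~\ref{thm:approx}, and the following questions remain.
\begin{itemize}
\item Is the best gap function for holes asymptotically equal to the best gap function for cycles?
\item What is the best approximation factor for \textsc{Chordal Vertex Deletion}? Subdividing edges reduces \textsc{Feedback Vertex Set} to it, and for that problem the factor $2$ is achievable~\cite{BBF}.
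\item Can the bound $\Oh(k^2\log k)$ of Huynh and Kwon~\cite{HK}, for holes of length at least $6$ in $C_4$-free graphs, be improved to $\Oh(k\log k)$? Tight clique models are available for these graphs, but their cycles do not distinguish holes of length $5$ from longer ones.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{AK} T. Abrishami and P. Knappe, \emph{The global structure of locally chordal graphs}, arXiv:2512.19044, 2025.

\bibitem{AKK} T. Abrishami, P. Knappe, and J. Kobler, \emph{Locally chordal graphs}, arXiv:2501.17320, 2025.

\bibitem{ALMSZa} A. Agrawal, D. Lokshtanov, P. Misra, S. Saurabh, and M. Zehavi, \emph{Feedback vertex set inspired kernel for chordal vertex deletion}, ACM Trans. Algorithms 15 (2018).

\bibitem{ALMSZb} A. Agrawal, D. Lokshtanov, P. Misra, S. Saurabh, and M. Zehavi, \emph{Polylogarithmic approximation algorithms for weighted-$\mathcal F$-deletion problems}, ACM Trans. Algorithms 16 (2020); arXiv:1707.04908.

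\bibitem{AKL} J. Ahn, E. J. Kim, and E. Lee, \emph{Towards constant-factor approximation for chordal/distance-hereditary vertex deletion}, Algorithmica 84 (2022), 2106--2133.

\bibitem{BBF} V. Bafna, P. Berman, and T. Fujito, \emph{A $2$-approximation algorithm for the undirected feedback vertex set problem}, SIAM J. Discrete Math. 12 (1999), 289--297.

\bibitem{BE} R. Bar-Yehuda and S. Even, \emph{A local-ratio theorem for approximating the weighted vertex cover problem}, Ann. Discrete Math. 25 (1985), 27--46.

\bibitem{BGNR} R. Bar-Yehuda, D. Geiger, J. Naor, and R. M. Roth, \emph{Approximation algorithms for the feedback vertex set problem with applications to constraint satisfaction and Bayesian inference}, SIAM J. Comput. 27 (1998), 942--959.

\bibitem{BP} J. R. S. Blair and B. Peyton, \emph{An introduction to chordal graphs and clique trees}, in: Graph Theory and Sparse Matrix Computation, Springer, 1993, 1--29.

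\bibitem{CHJR} W. Cames van Batenburg, T. Huynh, G. Joret, and J.-F. Raymond, \emph{A tight Erd\H{o}s-P\'osa function for planar minors}, Adv. Comb. (2019), Paper No. 2.

\bibitem{CMPRR} J. Czy\.zewska, T. Masa\v{r}\'ik, M. Pilipczuk, A. Reinald, and P. Rz\k{a}\.zewski, \emph{Induced Erd\H{o}s--P\'osa property for long holes, long thetas, and beyond}, arXiv:2607.07697, 2026.

\bibitem{DJKK} R. Diestel, R. W. Jacobs, P. Knappe, and J. Kurkofka, \emph{Canonical graph decompositions via coverings}, arXiv:2207.04855, 2022.

\bibitem{DR} R. Diestel and C. Rempel, \emph{Dense minors in graphs of large girth}, Combinatorica 25 (2005), 111--116.

\bibitem{EP} P. Erd\H{o}s and L. P\'osa, \emph{On independent circuits contained in a graph}, Canad. J. Math. 17 (1965), 347--352.

\bibitem{Farber} M. Farber, \emph{On diameters and radii of bridged graphs}, Discrete Math. 73 (1989), 249--260.

\bibitem{Gavril} F. Gavril, \emph{The intersection graphs of subtrees in trees are exactly the chordal graphs}, J. Combin. Theory Ser. B 16 (1974), 47--56.

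\bibitem{HK} T. Huynh and O. Kwon, \emph{On the Erd\H{o}s-P\'osa property for long holes in $C_4$-free graphs}, SIAM J. Discrete Math. 38 (2024); arXiv:2105.11799.

\bibitem{JP} B. M. P. Jansen and M. Pilipczuk, \emph{Approximation and kernelization for chordal vertex deletion}, SIAM J. Discrete Math. 32 (2018), 2258--2301.

\bibitem{KK} E. J. Kim and O. Kwon, \emph{Erd\H{o}s-P\'osa property of chordless cycles and its applications}, J. Combin. Theory Ser. B 145 (2020), 65--112; arXiv:1711.00667.

\bibitem{MNSW} F. Mousset, A. Noever, N. \v{S}kori\'c, and F. Weissenberger, \emph{A tight Erd\H{o}s-P\'osa function for long cycles}, J. Combin. Theory Ser. B 125 (2017), 21--32.

\bibitem{PW} M. Pontecorvi and P. Wollan, \emph{Disjoint cycles intersecting a set of vertices}, J. Combin. Theory Ser. B 102 (2012), 1134--1141.

\end{thebibliography}

\end{document}
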